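# Spectral multipliers, Hölder estimates and the weak maximum principle for finite elements with rough coefficients on graded meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Lagrange finite elements for $-\operatorname{div}(A\nabla\cdot)$, with $A$ bounded and measurable, on polyhedra in any dimension. The meshes may be algebraically graded and need not satisfy any angle condition beyond shape regularity. We prove a mesh-uniform Hörmander multiplier theorem, maximum-norm analyticity without logarithmic factors, and maximal regularity. The proof localizes functions of the Galerkin operator by Chebyshev expansion. It requires a discrete De Giorgi–Nash theorem, which we prove without a discrete maximum principle. We also obtain Schatz's weak maximum principle in this generality, in particular on nonconvex polyhedra. A counterexample shows that the range of grading exponents is optimal in dimensions $d\ge3$.

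## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and $k\ge1$. Let $\mathcal T$ be a finite conforming mesh of closed simplices $K\subset\mathbb R^d$ with diameters $h_K$, and let $\Omega$ be the interior of their union. Let $S_h$ be the space of continuous piecewise polynomials of degree at most $k$, and let $V_h$ be the subspace vanishing on $\partial\Omega$. Put
$$a(u,v)=\int_\Omega A\nabla u\cdot\nabla v,\qquad A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|,$$
where $A$ is real and measurable. We assume the following, for some $c_0>0$, $\Gamma\ge1$ and $\gamma\in[0,1)$.

* **(S)** Each cell $K$ contains a ball of radius $c_0h_K$.
* **(E)** For each $z\notin\Omega$ and $r>0$, the set $B_r(z)\setminus\Omega$ contains a ball of radius $c_0r$.
* **(G)** $h_{K'}\le\Gamma\,h_K^{1-\gamma}\big(h_K+\operatorname{dist}(K,K')\big)^{\gamma}$ for all cells $K,K'$.

Every polyhedron, Lipschitz or not, satisfies (E) for some $c_0$. For $\gamma=0$, condition (G) is quasi-uniformity. It also covers the usual algebraic grading towards any closed set $Z$, such as a set of corners, edges or interfaces:
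$$h_K\simeq h\,\big(h^{1/(1-\gamma)}+\operatorname{dist}(K,Z)\big)^\gamma .$$
To check this, use subadditivity of $r^\gamma$ and $h\lesssim h_K^{1-\gamma}$.

Constants depend only on $d,k,\Lambda,c_0,\Gamma,\gamma$ and on indicated parameters. Functions are extended by zero outside $\overline\Omega$. We write $\|\cdot\|_E$ for the $L^2(E)$ norm, $\|\cdot\|$ for the $L^2(\Omega)$ norm, and $\|\cdot\|_{q\to q}$ for the operator norm on $L^q(\Omega)$.

Let $P$ be the $L^2$ projection onto $V_h$, and define $L:V_h\to V_h$ by $(Lu,v)=a(u,v)$. For an open ball $B$, let $V_h(B)=\{v\in V_h:\operatorname{supp}v\subset B\}$. We call $u\in S_h$ *discrete harmonic in $B$* if $u=0$ on $B\cap\partial\Omega$ and $a(u,v)=0$ for all $v\in V_h(B)$.

### 1.2 Results

Fix $\psi\in C_c^\infty(1/4,4)$ with $\sum_{j\in\mathbb Z}\psi(4^j\lambda)=1$ for $\lambda>0$.

**Theorem 1 (functional calculus).** *Let $A$ be symmetric.*

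*(a) For $0<\theta<\pi/2$, $1\le q\le\infty$ and $z\ne0$,*
$$\|e^{-zL}P\|_{q\to q}+\|zLe^{-zL}P\|_{q\to q}\le C_\theta\qquad(|\arg z|\le\theta),$$
$$\|z(z+L)^{-1}P\|_{q\to q}\le C_\theta\qquad(|\arg z|\le2\theta).$$

*(b) Let $s>\frac{d}{2(1-\gamma)}$ be a noninteger and let $1<q<\infty$. For $F:(0,\infty)\to\mathbb C$,*
$$\|F(L)P\|_{q\to q}\le C_{q,s}\sup_{t>0}\|\psi\,F(t\,\cdot)\|_{C^s}.$$
*The corresponding weak $(1,1)$ bound also holds. In particular, $L$ has a mesh-uniform $H^\infty$-calculus of angle zero in the $L^q$ norm.*

*(c) If $1<p,q<\infty$, $u'+Lu=Pf$ and $u(0)=0$, then*
$$\|u'\|_{L^p(\mathbb R_+;L^q)}+\|Lu\|_{L^p(\mathbb R_+;L^q)}\le C_{p,q}\|f\|_{L^p(\mathbb R_+;L^q)}.$$

The next two theorems do not require symmetry.

**Theorem 2 (discrete De Giorgi–Nash theorem).** *There is $\alpha\in(0,1)$ such that every $u$ that is discrete harmonic in a ball $B_R$ satisfies:*

*(a) $\|\nabla u\|_{B_r}\le C(r/R)^{d/2-1+\alpha}\|\nabla u\|_{B_R}$ for concentric balls with $0<r\le R$;*

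*(b) $|u(y)-u(y')|\le C(|y-y'|/R)^\alpha R^{-d/2}\|u\|_{B_R}$ for $y,y'\in B_{R/2}$.*

*Moreover:*

*(c) If $p>d$ and $u\in V_h$ satisfies $a(u,v)=\int\mathbf f\cdot\nabla v$ for all $v\in V_h$, then*
$$\|u\|_{C^\beta(\overline\Omega)}\le C_{p,\operatorname{diam}\Omega}\|\mathbf f\|_{L^p},\qquad\beta=\min(\alpha/2,\,1-d/p).$$

Part (c) includes sources in $L^q$ with $q>d/2$, since these are divergences of such fields.

**Theorem 3 (weak maximum principle).** *If $u\in S_h$ and $a(u,v)=0$ for all $v\in V_h$, then*
$$\|u\|_{L^\infty(\Omega)}\le C\|u\|_{L^\infty(\partial\Omega)}.$$

**Theorem 4 (sharpness).** *Let $d\ge3$ and $k=1$. Theorems 1(a), 2(b) and 3 are false if $\gamma=1$ is allowed.*

### 1.3 Previous results

**Functional calculus.** On smooth domains, maximum-norm analyticity is due to Schatz, Thomée and Wahlbin [STW, TW], and maximal regularity to Geissert [Ge]. Li and Sun [LS] treated convex polyhedra with coefficients in $W^{1,d+\epsilon}$. Li [Li] treated the Laplacian on nonconvex polygons and polyhedra.

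A uniform $H^\infty$-calculus is known on smooth convex domains, by work of Li and Zhou and of Evangelopoulos-Ntemiris (see [EN]). The latter assumes $W^{2,q}$ regularity and $W^{1,q}$ stability of the Ritz projection. Bai, Cui and Li [BCL] obtained stochastic maximal regularity on convex polyhedra while avoiding this calculus.

All these results assume quasi-uniformity. On more general meshes, [BCT] gives resolvent bounds for $d\le2$, with a logarithmic loss when $d=2$. Theorem 1 removes coefficient regularity and convexity, allows graded meshes, and covers multipliers of finite smoothness. For $\gamma=0$, its threshold $s>d/2$ is that of the continuous theory [DOS].

**Hölder estimates.** Ko, Pustějovská and Süli [KPS, §3.7] describe a finite element De Giorgi theorem in three dimensions as a challenging open problem. Diening, Scharle and Süli [DSS], extending Aguilera and Caffarelli [AC], proved one for linear elements on shape-regular $A$-nonobtuse meshes. They do not need (G), but their angle condition couples the mesh to the coefficient. Theorem 2 has no such condition and holds for every degree.

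**Weak maximum principle.** For the Laplacian on quasi-uniform meshes, Schatz [Sc] proved it in polygons, and Leykekhman and Li [LL] in convex polyhedra. See [LQXY] for isoparametric elements, and [GQ] for nonobtuse meshes of nonconvex polyhedra. To my knowledge, Theorem 3 is new even for the Laplacian on general quasi-uniform meshes of a nonconvex polyhedron in $\mathbb R^3$.

### 1.4 Method

The usual proofs compare discrete and continuous Green's functions. For measurable coefficients, the regularity needed for that comparison is unavailable.

We start instead from the idea of Lang and Pereira [LP]. To sample random fields, they define a function of an elliptic operator through its Galerkin discretization and expand that function in Chebyshev polynomials. This reduces a nonlocal operator to repeated local operations. We use the expansion to prove estimates: the degree needed to approximate a function controls the spatial range of its kernel. Related uses of polynomials appear in [DMS, Ca]. On a graded mesh the largest eigenvalue reflects the smallest cell, so we expand in the resolvent $(1+tL)^{-1}$.

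This gives $L^2$ localization. Theorem 2 supplies the passage to pointwise bounds, in the spirit of Auscher [Au]. Its proof combines the compactness method of Avellaneda and Lin [AL] with the div–curl argument of Murat and Tartar [MT], which was applied to numerical schemes in [EG]. Theorem 3 follows from De Giorgi's iteration, with Widman's hole-filling device applied to the level parameter.

## 2. Elementary estimates

Let $I$ be Lagrange interpolation, let $a_K$ be the contribution of $K$ to $a$, and write $w_K=\max_Kw$.

For a polynomial $p$ of degree at most $k$, a point $y\in K$ and $0<r\le h_K$,
$$|p(y)|+r|\nabla p(y)|\le Cr^{-d/2}\|p\|_{K\cap B_r(y)}.\tag{2.1}$$
This is the inverse inequality on the copy of $K$ contracted about $y$ by the factor $r/h_K$.

For $v\in S_h$ and continuous $w$, the function $e=I(wv)-w_Kv$ equals $I((w-w_K)v)$ on $K$. Hence
$$\|e\|_K+h_K\|\nabla e\|_K\le C(\operatorname{osc}_Kw)\|v\|_K.\tag{2.2}$$
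If $\eta\ge0$ is Lipschitz, then $\operatorname{osc}_K\eta^2\le2\eta_Kh_K\operatorname{Lip}(\eta)$. So (2.2) and Young's inequality give
$$a_K(v,I(\eta^2v))\ge c\,\eta_K^2\|\nabla v\|_K^2-C\operatorname{Lip}(\eta)^2\|v\|_K^2.\tag{2.3}$$

For $\varphi\in C_c^\infty(\mathbb R^d)$ we have the standard superapproximation estimate
$$\|\nabla(\varphi v-I(\varphi v))\|_K\le C_\varphi h_K(\|v\|_K+\|\nabla v\|_K).\tag{2.4}$$
Indeed, modulo a polynomial reproduced by $I$, we have $\varphi v=(\varphi-\varphi_K)(v-v_K)+v_K\varphi$. The gradients of the first term and of its interpolant are bounded by $C_\varphi h_K\|\nabla v\|_{L^\infty(K)}$. The gradient of the interpolation error of the second term is bounded by $C_\varphi h_K|v_K|$. Now apply (2.1).

Put $h(x)=\max\{h_K:x\in K\}$ for $x\in\overline\Omega$. Applying (G) in both directions gives, for $y\in K$,
$$c\Big(1+\frac{|x-y|}{h(x)}\Big)^{-\gamma/(1-\gamma)}\le\frac{h_K}{h(x)}\le\Gamma\Big(1+\frac{|x-y|}{h(x)}\Big)^{\gamma}.\tag{2.5}$$

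Call $B_R$ *$\mu$-fine* if every cell meeting it has $h_K\le\mu R$. If $B_R$ is not $\mu$-fine, then every cell meeting it satisfies $\mu R\le\Gamma h_K^{1-\gamma}(h_K+2R)^\gamma$. Since $\gamma<1$, in that case
$$h_K\ge c_\mu R\quad\text{for every cell meeting }B_R.\tag{2.6}$$

## 3. Proof of Theorem 2

We use the classical theorem in the following form.

**De Giorgi–Nash estimate.** Let $Z$ be a closed, possibly empty, set satisfying (E) in place of $\mathbb R^d\setminus\Omega$. Let $u\in H^1(B_R)$ satisfy $\varphi u\in H_0^1(B_R\setminus Z)$ for all $\varphi\in C_c^\infty(B_R)$. Suppose that $\operatorname{div}(\bar A\nabla u)=0$ in $B_R\setminus Z$, where $\bar A$ is real, measurable and has ellipticity constant $\bar\Lambda$. Then
$$\|\nabla u\|_{B_r}\le C(r/R)^{d/2-1+2\alpha}\|\nabla u\|_{B_R}\qquad(r\le R),\tag{3.1}$$
where $C$ and $\alpha\in(0,1/2)$ depend only on $d,c_0,\bar\Lambda$.

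This is the combination of the interior and boundary oscillation estimates [GT, §§8.9–8.10] with the Caccioppoli and Poincaré inequalities. Below, $\bar\Lambda$ will depend only on $d$ and $\Lambda$, and this fixes $\alpha$.

For vectors with $\sigma\cdot\xi>0$, define
$$\mathcal A(\xi,\sigma)=\frac{\sigma\otimes\sigma}{\sigma\cdot\xi}+\mathrm{Id}-\frac{\xi\otimes\xi}{|\xi|^2}.\tag{3.2}$$
This matrix is symmetric, positive definite, and maps $\xi$ to $\sigma$. By homogeneity and compactness, it is uniformly elliptic on each set of nonzero pairs with $\sigma\cdot\xi\ge c(|\sigma|^2+|\xi|^2)$.

**Lemma 3.1.** *There are $\theta,\mu\in(0,1/16)$ such that every $u$ that is discrete harmonic in a $\mu$-fine ball $B_R$ satisfies*
$$\|\nabla u\|_{B_{\theta R}}\le\theta^{d/2-1+\alpha}\|\nabla u\|_{B_R}.$$

*Proof.* Fix $\theta$ and suppose that no $\mu$ works. The hypotheses are invariant under translation and scaling. We therefore find meshes, domains $\Omega_n$, coefficients $A_n$ and functions $u_n$, discrete harmonic in the $1/n$-fine ball $B_1$, with
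$$\|\nabla u_n\|_{B_1}=1,\qquad\|\nabla u_n\|_{B_\theta}>\theta^{d/2-1+\alpha}.$$

*Compactness.* Put $B=B_{1/2}$. If $B\subset\Omega_n$, subtract from $u_n$ its mean over $B$. Otherwise, by (E), $u_n$ vanishes on a ball of radius $c_0/2$ in $B_1$. In both cases $u_n$ is discrete harmonic in $B$ and bounded in $H^1(B)$. Along a subsequence:

* $u_n\to u$ weakly in $H^1(B)$ and strongly in $L^2(B)$;
* $\sigma_n:=A_n\nabla u_n\to\sigma$ weakly in $L^2(B)$;
* $\mathbb R^d\setminus\Omega_n$ converges in the Kuratowski sense to a closed, possibly empty, set $Z$.

Take limits of the balls in (E). For $z\in Z$ and $r>0$, we obtain a ball of radius $c_0r$ in $Z\cap B_r(z)$, and $u$ vanishes on its intersection with $B$. Thus $u$ vanishes at each of its Lebesgue points in $Z\cap B$, and hence quasi-everywhere there. By [AH, Theorem 9.1.3], $\varphi u\in H_0^1(B\setminus Z)$ for all $\varphi\in C_c^\infty(B)$.

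*The limit equation.* If $\varphi\in C_c^\infty(B\setminus Z)$, then $I\varphi$ is an admissible test function for large $n$, and $\nabla I\varphi\to\nabla\varphi$ uniformly. Hence $\operatorname{div}\sigma=0$ in $B\setminus Z$.

If $\varphi\in C_c^\infty(B)$, then $I(\varphi u_n)$ is admissible for large $n$. By (2.4), $\int\sigma_n\cdot\nabla(\varphi u_n)\to0$. Therefore
$$\lim_n\int\varphi\,\sigma_n\cdot\nabla u_n=-\int u\,\sigma\cdot\nabla\varphi=\int\varphi\,\sigma\cdot\nabla u.\tag{3.3}$$
The last equality comes from testing $\operatorname{div}\sigma=0$ with $\varphi u$.

We have $\sigma_n\cdot\nabla u_n\ge c_\Lambda(|\sigma_n|^2+|\nabla u_n|^2)$. Weak lower semicontinuity and (3.3), for all $\varphi\ge0$, give
$$\sigma\cdot\nabla u\ge c_\Lambda(|\sigma|^2+|\nabla u|^2)\quad\text{a.e. in }B.$$
Set $\bar A=\mathcal A(\nabla u,\sigma)$ where $\nabla u\neq0$, and $\bar A=\mathrm{Id}$ elsewhere. Then $\sigma=\bar A\nabla u$, so (3.1) applies to $u$.

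*Contradiction.* Choose $\varphi$ with $1_{B_\theta}\le\varphi\le1_{B_{2\theta}}$. By (3.3) and (3.1),
$$\theta^{d-2+2\alpha}\le\Lambda\int\varphi\,\sigma\cdot\nabla u\le C\|\nabla u\|_{B_{2\theta}}^2\le C\theta^{d-2+4\alpha}.$$
The constant does not depend on $\theta$, so this is false for a sufficiently small $\theta$. ∎

**Proof of (a).** Apply Lemma 3.1 to $B_R,B_{\theta R},B_{\theta^2R},\dots$ as long as these balls are $\mu$-fine. If all of them are, (a) follows. Otherwise (a) holds down to the radius $R'$ of the first ball that is not. For $r\le R'$, (2.6) and (2.1) give
$$\|\nabla u\|_{B_r}\le C(r/R')^{d/2}\|\nabla u\|_{B_{R'}},$$
which completes the proof.

**Proof of (b).** We first show that $\|\nabla u\|_{B_{3R/4}}\le CR^{-1}\|u\|_{B_R}$. If $B_R$ is $\mu$-fine, test with $I(\eta^2u)$, where $\eta$ is a cutoff between $B_{3R/4}$ and $B_{7R/8}$, and use (2.3). Otherwise use (2.6) and (2.1).

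Now apply (a) on the balls $B_{R/8}(y)$ with $y\in B_{5R/8}$. Morrey's Dirichlet growth theorem gives (b).

**A comparison estimate.** Suppose that $u\in V_h$ and $|a(u,v)|\le Q_R\|\nabla v\|$ for all $v\in V_h(B_R)$. Solving the Galerkin problem in $V_h(B_R)$ gives
$$u=u'+u'',\qquad u''\in V_h(B_R),\qquad\|\nabla u''\|\le\Lambda Q_R,\tag{3.4}$$
with $u'$ discrete harmonic in $B_R$. By (a),
$$\|\nabla u\|_{B_r}\le C(r/R)^{d/2-1+\alpha}\|\nabla u\|_{B_R}+CQ_R.$$
Suppose further that $Q_R\le QR^b$ for all $R\le1$, where $0<b<d/2-1+\alpha$. Campanato's iteration lemma [Gi, Ch. III, Lemma 2.1] then gives
$$\|\nabla u\|_{B_r}\le C_b(\|\nabla u\|_{B_1}+Q)\,r^b\qquad(r\le1).\tag{3.5}$$

**Proof of (c).** Here $Q_R=CR^{d/2-d/p}\|\mathbf f\|_{L^p}$. Use (3.5) with $b=d/2-1+\beta$, the global energy estimate, and Morrey's theorem. The supremum bound follows because $u=0$ on $\partial\Omega$. ∎

## 4. Chebyshev localization and proof of Theorem 1

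In this section $A$ is symmetric. For $t\ge0$ and $x\in\Omega$, put
$$J=(1+tL)^{-1}P,\qquad\rho=\sqrt t+h(x),\qquad\phi(y)=\big(1+|y-x|/\rho\big)^{1-\gamma}.$$
The operator $J$ is self-adjoint on $L^2(\Omega)$, with spectrum in $[0,1]$. We first show, by the exponential-weight method of Agmon and Davies, that it is almost local.

**Lemma 4.1.** *There is $\kappa\in(0,1)$ such that, for both weights $w=e^{\pm\kappa\phi}$,*
$$\|wJf\|+\sqrt t\,\|w\nabla Jf\|\le C\|wf\|.$$

*Proof.* For $y\in K$, (2.5) gives $h_K\le\Gamma\rho(1+|y-x|/\rho)^\gamma$. Hence $(\sqrt t+h_K)|\nabla\phi|\le C$ on $K$. It follows that $w\le w_K\le Cw$ on $K$, and
$$\operatorname{osc}_Kw^2\le C\kappa w_K^2\,\frac{h_K}{\sqrt t+h_K}.$$
We may take $f$ real. Let $u=Jf$ and $v=I(w^2u)$. By (2.2),
$$\|v-w_K^2u\|_K+\sqrt t\,\|\nabla(v-w_K^2u)\|_K\le C\kappa w_K^2\|u\|_K.$$
Put $X^2=\sum_Kw_K^2(\|u\|_K^2+t\|\nabla u\|_K^2)$. The identity $(u,v)+ta(u,v)=(f,v)$ yields
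$$cX^2\le C\kappa X^2+C\|wf\|X.$$
Choose $\kappa$ small. ∎

For $x\in\mathbb R^d$, define $\delta_x\in V_h$ by $(\delta_x,v)=v(x)$ for $v\in V_h$. Thus $\delta_x=0$ if $x\notin\Omega$. Put $m=\lceil d/2\rceil$ and $g_x=J^{m+1}\delta_x$, so that $(g_x,f)=(J^{m+1}f)(x)$.

**Lemma 4.2.** *We have*
$$\|e^{\kappa\phi}g_x\|\le C\rho^{-d/2}\qquad(x\in\Omega,\ t\ge0),\tag{4.1}$$
$$\|g_x-g_{x'}\|\le C\big(|x-x'|/\sqrt t\big)^{\alpha/2}t^{-d/4}\qquad(x,x'\in\mathbb R^d,\ t>0),\tag{4.2}$$
$$\|\nabla\delta_x\|\le Ch(x)^{-1-d/2}\qquad(x\in\Omega).\tag{4.3}$$

*Proof.* Suppose first that $\sqrt t\le h(x)$. Apply (2.1) on a largest cell containing $x$, followed by Lemma 4.1. This gives
$$|(J^{m+1}f)(x)|\le C\rho^{-d/2}\|e^{-\kappa\phi}f\|,$$
which is (4.1) by duality.

For $t=0$ we have $g_x=\delta_x$, and (2.5) gives $h(x)/h_K\le Ce^{\kappa\phi}$ on $K$. The inverse inequality and (4.1) now prove (4.3).

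For the remaining assertions, rescale to $t=1$ and fix any $x\in\mathbb R^d$. For $0\le j\le m$, let
$$u_j=L^jJ^{m+1}f=J^{m+1-j}(1-J)^jf,$$
and put $N=\sum_{j=0}^m\|u_j\|_{H^1(B_1(x))}$. We claim that
$$\|u_j\|_{B_r(x)}\le CNr^{b_j}\quad(r\le1),\qquad b_j=\min(m-j,\,d/2).$$

This is trivial for $j=m$. Assume it for $j+1$. Since $a(u_j,v)=(u_{j+1},v)$ and $b_{j+1}+1\ge b_j$, Poincaré's inequality allows $Q_R=CNR^{b_j}$ in the comparison estimate. By (3.5),
$$\|\nabla u_j\|_{B_r(x)}\le CNr^b,\qquad b=\min(b_j,\ d/2-1+\alpha/2).$$
Now apply Poincaré's inequality on dyadic balls and telescope the means. Because $b+1>b_j$ and $b_j\le d/2$,
$$r^{-d/2}\|u_j\|_{B_r(x)}\le CN\sum_{r\le2^{-i}\le1}2^{-i(b+1-d/2)}\le CNr^{b_j-d/2}.$$
This proves the claim.

For $j=0$ we have obtained
$$|u_0(x)|\le CN,\qquad\|\nabla u_0\|_{B_r(x)}\le CNr^{d/2-1+\alpha/2}.$$
The energy estimate gives $N\le C\|f\|$ for every $x$. By Morrey's theorem, $\|u_0\|_{C^{\alpha/2}(\mathbb R^d)}\le C\|f\|$, which gives (4.2). If $x\in\Omega$ and $h(x)\le1$, Lemma 4.1 gives $N\le C\|e^{-\kappa\phi}f\|$. This is the remaining case of (4.1). ∎

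For a function $F$, the operator $F(tL)P$ has the symmetric kernel
$$k_x(y)=(F(tL)\delta_x)(y)=\sum_iF(t\lambda_i)e_i(x)e_i(y),$$
where $(\lambda_i,e_i)$ are real orthonormal eigenpairs of $L$. Define
$$G(\xi)=\xi^{-m-1}F(\xi^{-1}-1),\qquad[F]_s=\|G\|_{C^s[0,1]},$$
whenever $G$ extends to a $C^s$ function on $[0,1]$. Then $k_x=G(J)g_x$.

**Lemma 4.3 (Chebyshev localization).** *For $s$ as in Theorem 1, there is $\varepsilon>0$ such that*
$$\int_{|y-x|\ge b\rho}|k_x(y)|\,dy\le C_s[F]_s(1+b)^{-\varepsilon}\qquad(b\ge0,\ x\in\Omega).\tag{4.4}$$

*Proof.* Normalize $[F]_s=1$, and fix $s'$ with $\frac d{2(1-\gamma)}<s'<s$. Let
$$G_n(\xi)=\sum_{i=0}^nc_iT_i(2\xi-1)$$
be the truncated Chebyshev series of $G$. Then $|c_i|\le2$. Jackson's theorem and the $O(\log n)$ bound on the Lebesgue constants give $\|G-G_n\|_\infty\le C(n+1)^{-s'}$. By the spectral theorem and (4.1),
$$\|(G-G_n)(J)g_x\|\le C(n+1)^{-s'}\rho^{-d/2}.$$

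By Lemma 4.1, $2J-1$ is bounded in the norm $\|e^{\kappa\phi}\cdot\|$. The recurrence $T_{i+1}(X)=2XT_i(X)-T_{i-1}(X)$ then bounds $T_i(2J-1)$ in this norm by $C_0^i$, for some $C_0\ge2$. Thus
$$\|e^{\kappa\phi}G_n(J)g_x\|\le CC_0^n\rho^{-d/2}.$$

On $\{|y-x|\ge b\rho\}$ we have $\phi\ge\Phi:=(1+b)^{1-\gamma}$. Taking $n=\lfloor\kappa\Phi/(2\log C_0)\rfloor$ gives
$$\|k_x\|_{\{|y-x|\ge b\rho\}}\le C\rho^{-d/2}\big(e^{-\kappa\Phi/2}+\Phi^{-s'}\big)\le C\rho^{-d/2}(1+b)^{-s'(1-\gamma)}.$$
Cauchy–Schwarz on dyadic shells proves (4.4), with $\varepsilon=s'(1-\gamma)-d/2$. ∎

**Proof of Theorem 1(a).** Take $b=0$ in (4.4). By symmetry of the kernel and Schur's test,
$$\|F(tL)P\|_{q\to q}\le C_s[F]_s\qquad(1\le q\le\infty).$$
Apply this with $t=|z|$ to $F(\lambda)=e^{-\zeta\lambda}$ and $F(\lambda)=\zeta\lambda e^{-\zeta\lambda}$, where $\zeta=z/|z|$. The corresponding functions $G$ are smooth on $[0,1]$, uniformly for $|\arg\zeta|\le\theta$.

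For the resolvent bound, integrate $ze^{-z\tau}e^{-\tau L}P$ along the ray $\arg\tau=-\frac12\arg z$.

**Proof of Theorem 1(b).** Normalize the supremum in the statement to one. Put $F_j(\lambda)=\psi(\lambda)F(4^{-j}\lambda)$. Then $[F_j]_s\le C$, and the kernel of $F(L)P$ is the finite sum of the kernels $k_x^j=F_j(4^jL)\delta_x$.

We use an elementary observation. Suppose that $0<\tau\le1$, that $\|f\|\le C\tau r^{-d/2}$, and that $\int_{|y-x|\ge br}|f|\le Cb^{-\varepsilon}$ for $b\ge2$. Splitting at $b=2\tau^{-1/d}$ gives $\|f\|_{L^1}\le C\tau^{\varepsilon_1}$, where $\varepsilon_1=\min(1/2,\varepsilon/d)$.

Since $|F_j(\lambda)|\le C\sqrt\lambda$, (4.3) gives $\|k^j_x\|\le C2^jh(x)^{-1-d/2}$. The observation and (4.4) yield
$$\|k_x^j\|_{L^1}\le C\big(2^j/h(x)\big)^{\varepsilon_1}\qquad\text{if }2^j\le h(x).\tag{4.5}$$

Now fix distinct $x,x'\in\mathbb R^d$ and put $\ell=|x-x'|$. Let $H$ be the largest value of $h$ at those of $x,x'$ that lie in $\Omega$, with $H=0$ if neither does. The observation, (4.2) and (4.4) yield
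$$\|k_x^j-k_{x'}^j\|_{L^1}\le C(\ell/2^j)^{\alpha\varepsilon_1/2}\qquad\text{if }2^j\ge\max(\ell,H).\tag{4.6}$$

We claim that
$$\sum_j\int_{|y-x|\ge2\ell}|k_x^j(y)-k_{x'}^j(y)|\,dy\le C.\tag{4.7}$$
The indices covered by (4.6) contribute a geometric series. For the others, we estimate the two kernels separately. Let $z\in\{x,x'\}\cap\Omega$, and note that $|y-z|\ge\ell$ in the region of integration.

* The terms with $2^j\le h(z)$ have bounded sum, by (4.5).
* The terms with $h(z)<2^j\le\ell$ are at most $C(2^j/\ell)^\varepsilon$, by (4.4).
* Any remaining index satisfies $\max(\ell,h(z))<2^j<H$. In that case $\ell<H$, so (2.5) gives $h(z)\ge cH$. There are at most $C$ such indices, and each term is bounded by (4.4).

This proves (4.7), which is Hörmander's condition. The operator is bounded on $L^2(\mathbb R^d)$ by the spectral theorem. The Calderón–Zygmund theorem [St, Ch. I, §5] and duality give the weak $(1,1)$ and $L^q$ bounds. By Cauchy's estimates, these apply to every bounded holomorphic function on a sector around $(0,\infty)$.

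**Proof of Theorem 1(c).** We use the Dore–Venni theorem in the form of [PS]: on a UMD space, a sectorial operator with bounded imaginary powers of angle less than $\pi/2$ has maximal $L^p$ regularity on $\mathbb R_+$.

By (a) and (b), these hypotheses hold uniformly on $(V_h,\|\cdot\|_{L^q})$, and $P$ is uniformly bounded on $L^q$. The resulting constant is also uniform. Otherwise, take a sequence of operators whose constants tend to infinity. Their $\ell^q$ direct sum satisfies the same hypotheses on a closed subspace of an $L^q$ space, and the theorem gives a contradiction. ∎

## 5. Proof of Theorem 3

Interpolating a truncation $(v-\ell)_+$ creates errors on the cells that cross the level $\ell$. The next lemma shows that these errors are harmless when the oscillation on each cell is small.

**Lemma 5.1.** *There is $\tau\in(0,1)$, and for each $N\ge1$ there is $\epsilon_0(N)>0$, with the following property. Let $z\in\partial\Omega$ and $0<\epsilon\le\epsilon_0(N)$. Let $v\in S_h$ satisfy $a(v,\chi)=0$ for all $\chi\in V_h$. Suppose that:*

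* *$v\le0$ on $\partial\Omega$, and $v\le1$ on $B_R(z)$;*
* *every cell meeting $B_R(z)$ has $\epsilon^NR\le h_K\le\epsilon R$;*
* *every such cell with $\max_Kv>0$ has $\operatorname{osc}_Kv\le\epsilon$.*

*Then $v\le1-\tau/4$ on $B_{R/8}(z)$.*

*Proof.* Take $z=0$ and $R=1$. For $\ell\ge0$, put $v_\ell=(v-\ell)_+$. This function is Lipschitz on $\mathbb R^d$ and vanishes outside $\Omega$.

*Step 1: an energy inequality with a level shift.* Let $1/4\le r<r'\le1$ with $r'-r\ge4\epsilon$. Let $\eta$ be a cutoff between $B_r$ and $B_{(r+r')/2}$. Let $\mathcal T_\ell$ be the set of cells meeting $\operatorname{supp}\eta$ with $\max_Kv>\ell$, and put
$$E(\ell)=\sum_{K\in\mathcal T_\ell}\eta_K^2\|\nabla v\|_K^2.$$
The function $E$ is nonincreasing, and $E(0)\le C\epsilon^{-2N}$ by the inverse inequality.

Test with $\chi=I(\eta^2v_\ell)\in V_h$, which vanishes on cells outside $\mathcal T_\ell$. On cells where $v\ge\ell$, apply (2.3) to $v-\ell$. These cells include all of $\mathcal T_{\ell+\epsilon}$. On every other cell of $\mathcal T_\ell$, the function $v$ takes the value $\ell$. There $v_\ell\le\operatorname{osc}_Kv$, so $\|\nabla\chi\|_K\le C\eta_K^2\|\nabla v\|_K$. Summing over cells gives
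$$E(\ell+\epsilon)\le C_1\big(E(\ell)-E(\ell+\epsilon)\big)+C(r'-r)^{-2}\|v_\ell\|_{B_{r'}}^2.$$
With $\vartheta=C_1/(1+C_1)<1$, this becomes
$$E(\ell+\epsilon)\le\vartheta E(\ell)+C(r'-r)^{-2}\|v_\ell\|^2_{B_{r'}}.$$
Iterating $\lfloor\epsilon^{-1/2}\rfloor$ times, we obtain, for $\ell'\ge\ell+\sqrt\epsilon$,
$$\|\nabla v_{\ell'}\|_{B_r}^2\le C(r'-r)^{-2}\|v_\ell\|_{B_{r'}}^2+\omega,\qquad\omega=C\epsilon^{-2N}\vartheta^{1/\sqrt\epsilon}.\tag{5.1}$$
The error $\omega$ tends to zero faster than every power of $\epsilon$.

*Step 2: shrinking the level set.* Fix $n\ge2$, to be chosen independently of $N$ and $\epsilon$. Put $\ell_i=1-2^{-i}$. For $\epsilon$ small in terms of $n$ and $N$, (5.1) gives
$$\|\nabla v_{\ell_i}\|_{B_{1/2}}\le C2^{-i}\qquad(1\le i\le n).$$
By (E), the function $\min(v_{\ell_i},2^{-i-1})$ vanishes on a ball of radius $c_0/2$ in $B_{1/2}$. The $L^1$ Poincaré inequality and Cauchy–Schwarz therefore give, for $1\le i<n$,
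$$|\{v\ge\ell_n\}\cap B_{1/2}|\le C\,|\{\ell_i<v<\ell_{i+1}\}\cap B_{1/2}|^{1/2}.$$
Squaring and summing over $i$ yields $|\{v\ge\ell_n\}\cap B_{1/2}|\le Cn^{-1/2}$.

*Step 3: iteration.* Put $\tau=2^{-n}$ and
$$t_j=\ell_n+\tfrac\tau2(1-2^{-j}),\qquad r_j=\tfrac14(1+2^{-j}),\qquad Y_j=\tau^{-2}\|v_{t_j}\|_{B_{r_j}}^2.$$
The sequence $Y_j$ is nonincreasing, and $Y_0\le Cn^{-1/2}$. Also,
$$|\{v>t_{j+1}\}\cap B_{r_{j+1}}|\le4^{j+2}Y_j.$$

Let $j_*=\lfloor\frac14\log_2(1/\epsilon)\rfloor$. For small $\epsilon$, (5.1) applies to consecutive levels and radii whenever $j<j_*$. Hölder's inequality and the embedding $H^1\subset L^{2d/(d-1)}$ give
$$Y_{j+1}\le C_28^jY_j^{1/d}(Y_j+\omega\tau^{-2}),$$
with $C_2\ge1$ independent of $n$ and $N$.

Put $Z_j=(2C_28^d)^d8^{dj}Y_j$. As long as $Y_j\ge\omega\tau^{-2}$, we have $Z_{j+1}\le Z_j^{1+1/d}$. Choose $n$ so that the bound on $Y_0$ forces $Z_0\le1/2$. Then
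$$Y_{j_*}\le\max\big(\omega\tau^{-2},\ 2^{-(1+1/d)^{j_*}}\big),$$
and this tends to zero faster than every power of $\epsilon$.

Suppose that $v(y)>1-\tau/4$ for some $y\in B_{1/8}$. For small $\epsilon$, a cell $K$ containing $y$ lies in $B_{1/4}$, and $v-t_{j_*}\ge\tau/8$ on $K$. Hence $Y_{j_*}\ge|K|/64\ge c\epsilon^{Nd}$, a contradiction. ∎

**Proof of Theorem 3.** Put $D(x)=\operatorname{dist}(x,\partial\Omega)$ and
$$M=\|u\|_{L^\infty(\Omega)},\qquad M(b)=\sup\{|u(x)|:x\in\overline\Omega,\ D(x)\le b\,h(x)\}.$$
Thus $M(0)=\|u\|_{L^\infty(\partial\Omega)}$, and $M(b)=M$ for large $b$. We may assume $M>0$.

*Reduction to a boundary layer.* We show that there is $\beta'>0$ such that
$$M(2b)\le M(b)+Cb^{-\beta'}M\qquad(b\ge C).\tag{5.2}$$

If a cell $K$ contains a point $y$ with $|u(y)|>M(b)$, then $D(y)>bh_K$. Theorem 2(b) in $B_{D(y)}(y)$ gives
$$\operatorname{osc}_Ku\le Cb^{-\alpha}M.\tag{5.3}$$

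Fix $x$ with $D(x)\le2bh(x)$, and let $z$ be a nearest boundary point. For $0\le i\le i_*=\lfloor\log_8b\rfloor$, put
$$R_i=3\cdot8^ib\,h(x),\qquad U_i=\sup_{B_{R_i}(z)}(u-M(b))_+.$$
By (2.5), cells meeting $B_{R_i}(z)$ satisfy
$$cb^{-2/(1-\gamma)}\le h_K/R_i\le Cb^{-(1-\gamma)}.\tag{5.4}$$

Take $\beta=\frac13\min(\alpha,1-\gamma)$, $\epsilon=b^{-\beta}$ and $N=3/(\beta(1-\gamma))$. Suppose that $U_0\ge\epsilon M$. Then every $U_i\ge\epsilon M$. For $b\ge C$, (5.3) and (5.4) show that Lemma 5.1 applies to $(u-M(b))/U_i$ in $B_{R_i}(z)$. Hence $U_{i-1}\le(1-\tau/4)U_i$ for $1\le i\le i_*$. Whether or not $U_0\ge\epsilon M$, we conclude that
$$u(x)-M(b)\le U_0\le\max\big(\epsilon,(1-\tau/4)^{i_*}\big)M.$$
Applying the same argument to $-u$ proves (5.2).

Summing (5.2) over dyadic values of $b$, we find a constant $b_0$ such that
$$M\le M(b_0)+M/4.\tag{5.5}$$

*The boundary layer.* Let $g\in S_h$ agree with $u$ at the boundary nodes and vanish at all other nodes. Then $\|g\|_{L^\infty}\le CM(0)$.

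Fix $x$ with $D(x)\le b_0h(x)$. Let $R=b_1h(x)$, where $b_1>2b_0$. By (2.5), cells meeting $B_R(x)$ have $h_K\ge c_{b_1}R$. Therefore
$$|a(u-g,v)|=|a(g,v)|\le C_{b_1}R^{d/2-1}M(0)\|\nabla v\|\qquad(v\in V_h(B_R(x))).$$
Decompose $u-g=u'+u''$ as in (3.4). Poincaré's inequality and (2.1) give $\|u''\|_{L^\infty}\le C_{b_1}M(0)$.

The function $u'$ is discrete harmonic in $B_R(x)$ and vanishes at the boundary points nearest to $x$. By Theorem 2(b),
$$|u'(x)|\le C(b_0/b_1)^\alpha\big(M+C_{b_1}M(0)\big).$$
Choose $b_1$ so that $C(b_0/b_1)^\alpha\le1/4$. Then $M(b_0)\le M/4+CM(0)$. With (5.5), this proves the theorem. ∎

Schatz's extension argument [Sc] now applies to nonconvex polyhedra.

**Corollary 5.2.** *Let $d=3$ and $A=\mathrm{Id}$. Suppose that $\mathcal T$ is part of a quasi-uniform mesh of size $h$ of a convex polyhedron $\Omega'$. Then the Ritz projection $\Pi$ onto $V_h$ satisfies*
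$$\|\Pi u\|_{L^\infty}\le C\log(2+1/h)\|u\|_{L^\infty}\qquad(u\in H_0^1(\Omega)\cap C(\overline\Omega)),$$
*where $C$ also depends on $\Omega'$ and on the regularity constants of its mesh.*

*Proof.* The bound holds for the Ritz projection $\Pi'$ on $\Omega'$ [LV]. Extend $u$ by zero and apply Theorem 3 to $(\Pi'u)|_\Omega-\Pi u$, whose boundary values are those of $\Pi'u$. ∎

## 6. Proof of Theorem 4

*A self-similar mesh.* Let $\Omega$ be an open simplex containing $0$, with vertices $p_0,\dots,p_d$. Put $\Sigma=\overline\Omega\setminus\frac12\Omega$. Give $\Sigma$ the staircase triangulation: over the facet with indices $i_1<\dots<i_d$, take the cells
$$[p_{i_1},\dots,p_{i_l},\,p_{i_l}/2,\dots,p_{i_d}/2],\qquad1\le l\le d.$$
Their dilates by powers of two form a conforming, shape-regular mesh of $\mathbb R^d\setminus\{0\}$.

Let $W_\zeta$ be the space of continuous piecewise linear functions on this mesh with $v(x/2)=\zeta v(x)$. Such a function is determined by the values $v(p_i)$, which are arbitrary. Fix
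$$1<\zeta<2^{d/2-1},\qquad\zeta'=2^{d-2}/\zeta\ne\zeta.$$
Choose $u\in W_\zeta$ with distinct values at the $2(d+1)$ vertices of $\Sigma$.

*A coefficient for which $u$ is discrete harmonic.* We claim that there is a piecewise constant field $\sigma$ on $\Sigma$ such that
$$\sigma\cdot\nabla u>0\ \text{ on each cell},\qquad\int_\Sigma\sigma\cdot\nabla v=0\ \text{ for all }v\in W_{\zeta'}.\tag{6.1}$$

Suppose not. As $\sigma$ ranges over the fields satisfying the second condition, the vectors $(\int_K\sigma\cdot\nabla u)_K$ form a subspace that misses the open positive orthant. By separation, there are numbers $c_K\ge0$, not all zero, and $v\in W_{\zeta'}$ such that $\nabla v=c_K\nabla u$ on each cell of $\Sigma$.

Tangential derivatives agree across facets, and $u$ is nonconstant on every edge. Hence all the $c_K$ equal one number $c>0$, and $v=cu+c'$ on $\Sigma$. Comparing the values at $p_i$ and $p_i/2$ gives
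$$c(\zeta-\zeta')u(p_i)=(\zeta'-1)c'\qquad\text{for all }i.$$
This is impossible because the $u(p_i)$ are distinct. So (6.1) holds.

Set $A=\mathcal A(\nabla u,\sigma)$ on $\Sigma$, using (3.2), and extend it by $A(x/2)=A(x)$. This coefficient is symmetric and uniformly elliptic.

Let $\varphi_i$ be the hat function at $p_i$. On $\Sigma$, the function $\varphi_i+\zeta'\varphi_i(2\,\cdot)$ agrees with an element of $W_{\zeta'}$. Since $\zeta\zeta'2^{2-d}=1$, a change of variables in (6.1) gives
$$\int_{\Sigma\cup2\Sigma}A\nabla u\cdot\nabla\varphi_i=0.$$
By scaling, $u$ satisfies the Galerkin equation at every vertex.

*Finite meshes.* For $n\ge2$, let $\mathcal T_n$ consist of the cells in $\overline\Omega\setminus2^{-n}\Omega$ and the single cell $K_n=2^{-n}\overline\Omega$. On each cell, $h_K\simeq2^{-n}+|x|$. These meshes therefore satisfy (S), (E) and (G) uniformly, with $\gamma=1$.

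Let $\tilde u_n$ interpolate $u$ on $\mathcal T_n$. Let $u_n$ solve the homogeneous Galerkin equations on $\mathcal T_n$ with the same boundary values. The residual of $\tilde u_n$ vanishes at all interior vertices except those of $K_n$, where it is $O(\zeta^n2^{-n(d-2)})$. The inverse and Sobolev inequalities give
$$\|v\|_{L^\infty(K_n)}\le C2^{n(d/2-1)}\|\nabla v\|\qquad(v\in V_h).$$
Consequently,
$$\|\nabla(u_n-\tilde u_n)\|\le C(\zeta2^{1-d/2})^n\longrightarrow0.$$

Thus $u_n$ is bounded in $L^2$, has fixed boundary values, and converges to $u$ at each fixed vertex. Since $\zeta>1$, the function $u$ is unbounded near $0$. This contradicts the conclusions of Theorems 2(b) and 3.

*The semigroup.* Let $g$ agree with $u$ at the $p_i$ and vanish at the other vertices. The functional $-a(g,v)$ depends only on $v|_\Sigma$. It therefore equals $(f,v)$ for a bounded function $f$ independent of $n$, and $u_n-g=L^{-1}Pf$.

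Suppose that $\|e^{-tL}P\|_{\infty\to\infty}$ were bounded uniformly in $n$ and $t$. Interpolating with $\|e^{-tL}P\|_{2\to2}\le e^{-ct}$ and integrating in $t$ would bound $u_n$ in $L^q$ for every finite $q\ge2$. Fatou's lemma would then give $u\in L^q(\Omega)$. This is false when $\zeta^q\ge2^d$. ∎
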